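# Capacity-order large deviations for the stationary voter model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The stationary measures of the voter model on $\mathbb Z^d$, $d\ge3$, are basic examples of strongly correlated, non-Gibbsian random fields. Their fluctuations are Gaussian, but to our knowledge their large deviations have only been estimated up to constants in the exponent. We prove a large deviation principle at speed $N^{d-2}$ for the density profile. The rate function is strictly convex, and is the time marginal of a local action for a forced diffusion equation. As applications, we obtain the exact exponential rate for consensus in a large convex region, and the exact rates for occupation times in dimensions three and four, whose orders were found by Bramson, Cox and Griffeath in 1988. In dimension four the rate is explicit.

## 1 Introduction

### 1.1 Rare events in strongly correlated fields

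For a Gibbs measure in the uniqueness regime, changing the density in a region of diameter $N$ has probability exponentially small in $N^d$. When correlations decay like $|x|^{2-d}$, the natural exponent is instead $N^{d-2}$, the order of the capacity of the region. Large deviation principles at this speed are known for the Gaussian free field (Bolthausen and Deuschel, 1993) and for random interlacements (Li and Sznitman, 2015). Both models have explicit Laplace functionals.

The stationary voter model has the same correlation decay, but it has neither a Hamiltonian nor an explicit Laplace functional, and its dynamics are not reversible. The goal of this paper is to find its large deviations.

### 1.2 The voter model and its stationary measures

In the voter model $\eta_t\in\{0,1\}^{\mathbb Z^d}$, each site copies a uniformly chosen neighbour at rate one. Site $x$ therefore flips at rate
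$$c_x(\eta)=\frac1{2d}\sum_{y\sim x}1\{\eta(x)\ne\eta(y)\}.$$
Let $k_t(x,y)$ and $P_t$ be the kernel and semigroup of the rate one simple random walk. Let $G(x)=\int_0^\infty k_t(0,x)\,dt$, and let $\gamma=1/G(0)$ be the escape probability. Throughout, $d\ge3$ and $\rho\in(0,1)$ are fixed. We use the following facts; see Liggett (1985) for the first three.

* **Duality.** For finite $A$, the vector $(\eta_t(x))_{x\in A}$ has the law of $\eta_0$ evaluated at the time $t$ positions of coalescing walks started from $A$. We write $\xi^A_t$ for the set of these positions.
* **Equilibrium.** Started from the product measure of density $\rho$, the process converges in law to a stationary measure $\nu_\rho$, with covariance $\gamma\rho(1-\rho)G(x-y)$.
* **Positive correlations** (Harris, 1977). Increasing events are positively correlated under $\nu_\rho$, and under the law of $\eta_t$ for deterministic $\eta_0$.
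* **Density decay** (Bramson and Griffeath, 1980). Uniformly in $A$ and $x$, $\Pr(x\in\xi^A_t)\le C/t$.

We also use $k_t(x,y)\le Ct^{-d/2}$ and, for $d=4$, $G(x)\sim2/(\pi^2|x|^2)$ (Lawler and Limic, 2010). Unless stated otherwise, $(\eta_t)_{t\le0}$ is the stationary process with marginal $\nu_\rho$.

### 1.3 Earlier results on fluctuations and large deviations

The fluctuations of $\nu_\rho$ converge to a Gaussian free field (Bramson and Griffeath, 1979; Zähle, 2001). The hydrodynamics were studied by Presutti and Spohn (1983), and central limit theorems for occupation times are due to Cox and Griffeath (1983).

The failure of volume-order large deviations for $\nu_\rho$, and its link to non-Gibbsianness, was raised by Lebowitz and Schonmann (1988); see also van Enter et al. (1993). Duality and density decay give a lower bound $\exp(-CN^{d-2})$ for consensus in a box, and upper bounds for such events play a central role in Ráth and Valesin (2017). For the occupation time of a site, Bramson et al. (1988) found the orders $\sqrt t$, $t/\log t$ and $t$ for $d=3$, $d=4$ and $d\ge5$, with non-matching constants. The planar case was treated by Maillard and Mountford (2009). We are not aware of a large deviation principle for $\nu_\rho$ at speed $N^{d-2}$, or of the exact occupation time rates for $d=3,4$.

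Our proofs follow the exponential martingale and change of measure scheme of Kipnis et al. (1989), and the rate function is a quasi-potential in the sense of Bertini et al. (2015). The usual replacement lemma rests on reversible product measures, which are unavailable here. We substitute a replacement over a fixed microscopic time, derived from duality. The law of large numbers for the tilted process is of the type proved by Cox et al. (2013), although we need a version that is uniform over many scales. The variational problem that appears for $d=4$ was found by Chang et al. (2004) for the planar exclusion process.

### 1.4 Outline

Section 2 defines the rate function and states the large deviation principle, and Section 3 gives its basic properties. In Section 4 we represent the field by its driving noise and state two general bounds. Section 5 contains the applications to consensus and occupation times, and Section 6 is a discussion. The proofs are collected in Appendix A.

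## 2 A diffusion-based rate function

Let $H=(-\infty,0]\times\mathbb R^d$ and $\mathcal A=\Delta/(2d)$. For $w\in L^2(H)$ put
$$\mathcal Gw(t)=\int_{-\infty}^te^{(t-s)\mathcal A}w(s)\,ds .$$
By Plancherel's theorem, $\int_0^\infty\|e^{s\mathcal A}g\|_2^2\,ds=d\,\|g\|_{\dot H^{-1}}^2$. Hence $\mathcal Gw(t)$ lies in $\dot H^1$, the space of functions in $L^{2d/(d-2)}$ with square integrable gradient, and
$$\|\nabla\mathcal Gw(t)\|_2^2\le d\,\|w\|_2^2. \tag{1}$$

Let $\mathcal X$ be the set of pairs of measurable functions $p:H\to[0,1]$ and $m:\mathbb R^d\to[0,1]$. With the weak-$*$ topology it is compact and metrisable. If there is $w\in L^2(H)$ with
$$p=\rho+\mathcal Gw,\qquad m=\rho+\mathcal Gw(0), \tag{2}$$
then $w=\partial_tp-\mathcal Ap$, and we define
$$J(p,m)=\int_H\frac{w^2}{4\gamma\,p(1-p)}, \tag{3}$$
with $0/0=0$. Otherwise $J(p,m)=\infty$. The spatial rate function is the marginal
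$$I(m)=\inf_pJ(p,m).$$

For real $N\ge1$, define the profiles $p^N(t,x)=\eta_{N^2t}(\lfloor Nx\rfloor)$ and $m^N=p^N(0,\cdot)$.

**Theorem 1.** *As $N\to\infty$, the pair $(p^N,m^N)$ satisfies the large deviation principle in $\mathcal X$ with speed $N^{d-2}$ and good rate function $J$. In particular, under $\nu_\rho$ the profile $m^N$ satisfies the large deviation principle with speed $N^{d-2}$ and good rate function $I$.*

*Proof.* The first statement is proved in Appendix A.5, using the bounds of Section 4. The second follows by contraction. ∎

## 3 Properties of the rate function

**Proposition 1.**

(a) *$J$ and $I$ are lower semicontinuous, and strictly convex where they are finite.*

(b) *$I$ is translation invariant, and $I\{m(\cdot/\lambda)\}=\lambda^{d-2}I(m)$ for $\lambda>0$.*

(c) *If $I(m)<\infty$, then $m-\rho\in\dot H^1$ and $I(m)\ge\|\nabla m\|_2^2/(d\gamma)$. Conversely, if $m-\rho\in\dot H^1$ and both $m$ and $\rho$ take values in $[\delta,1-\delta]$, then*
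$$I(m)\le\frac{\|\nabla m\|_2^2}{4d\gamma\,\delta(1-\delta)}.$$

*Proof.* See Appendix A.1. ∎

For $\rho=1/2$ and $m$ uniformly close to $\rho$, the two bounds in (c) agree to first order with the action of the limiting free field.

## 4 Martingale representation

### 4.1 The driving noise

Let $\Gamma=(-\infty,0]\times\mathbb Z^d$, with Lebesgue times counting measure. Integrals and norms in this section refer to $\Gamma$. The lattice analogue of $\mathcal G$ is
$$Vw(t,x)=\int_{-\infty}^t\sum_yk_{t-s}(x,y)\,w(s,y)\,ds,$$
and $V^*$ is its adjoint.

Let $\Pi_t(x)$ count the flips at $x$, and abbreviate $c=c_x(\eta_t)\le1$. For predictable $F$, put
$$S(F)=\sum_x\int F(t,x)\{d\Pi_t(x)-c\,dt\}.$$
We say that $S(F)$ has *envelope* $b$ if $|F|\le b$ for a deterministic $b\in L^2\cap L^\infty$. The stochastic exponential
$$Z(F)=\exp\Big\{S(F)-\int c\,(e^F-1-F)\Big\}$$
has mean at most one, and mean exactly one if $b$ has bounded support. Therefore
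$$\mathrm E\,e^{S(F)}\le e^{\|b\|_2^2}\qquad\text{if }\|b\|_\infty\le1. \tag{4}$$

Given a speed $a_N\to\infty$, we call a sequence $S_N$ *negligible* if it has envelopes with $\|b_N\|_\infty\to0$ and $\|b_N\|_2^2=o(a_N)$. Applying (4) to $\pm\lambda S_N$ with $\lambda$ arbitrarily large gives, for every $\delta>0$,
$$a_N^{-1}\log\Pr(|S_N|>\delta a_N)\to-\infty. \tag{5}$$

For deterministic $\varphi$, write $\hat\varphi=\{1-2\eta_{t-}(x)\}\varphi$ and $M(\varphi)=S(\hat\varphi)$. For $\tau\ge0$, define the forecast
$$U(t,x)=P_\tau\eta_{t-\tau}(x).$$
The drift of $\eta_t(x)$ is the random walk generator applied to $\eta_t$. Moreover $P_r\eta(x)\to\rho$ in $L^2(\nu_\rho)$ as $r\to\infty$, since the covariances tend to zero. Dynkin's formula therefore gives
$$U(t,x)-\rho=M(\psi_{t,x}),\qquad\psi_{t,x}(s,y)=k_{t-s}(x,y)\,1\{s\le t-\tau\}. \tag{6}$$
Taking $\tau=0$ and integrating, we obtain
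$$\int h\,(\eta-\rho)=M(V^*h),\qquad h\in L^1. \tag{7}$$

### 4.2 Local equilibrium

**Lemma 1.** *There is a function $\varepsilon(\tau)\to0$, as $\tau\to\infty$, such that for all deterministic $v\in L^1\cap L^\infty$,*
$$\int v\,(\eta-U)=S_1,\qquad\Big|\int v\,\{c-2\gamma U(1-U)\}-S_2\Big|\le\varepsilon(\tau)\|v\|_1 .$$
*Here $S_1$ and $S_2$ are stochastic integrals with an envelope $b$ satisfying $\|b\|_r\le2\tau\|v\|_r$ for $r=1,2,\infty$.*

*Proof.* See Appendix A.2. ∎

### 4.3 Upper and lower bounds

The next two results need no spatial regularity. This lets us use them both on one macroscopic scale and across a logarithmic range of scales.

**Proposition 2.** *Let $a_N\to\infty$, $\|\varphi_N\|_\infty\to0$ and $\|\varphi_N\|_2^2=O(a_N)$. For arbitrary deterministic $p_N:\Gamma\to[0,1]$, put*
$$X_N=M(\varphi_N)-\gamma\int\varphi_N^2\{p_N^2+(1-2p_N)\eta\}.$$
*Then $\limsup a_N^{-1}\log\Pr(X_N\ge ya_N)\le-y$ for every real $y$.*

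*Proof.* Lemma 1 replaces $c$ by a concave function of $U$, which lies below its tangent at $p_N$. See Appendix A.3. ∎

**Proposition 3.** *Let $a_N\to\infty$, and let $w_N$ have bounded support, with $\|w_N\|_\infty\to0$ and $\|w_N\|_2^2=O(a_N)$. Assume the following two conditions.*

(i) *For some $\delta>0$ and all large $N$, the function $p_N=\rho+Vw_N$ takes values in $[\delta,1-\delta]$.*

(ii) *For each $C$ there are $B<\infty$ and functions $1\le f_N\le B$ such that $C\,V(|w_N|f_N)\le f_N$ for all large $N$.*

*Let $\psi_N^1,\dots,\psi_N^n$ be bounded functions with $\|\psi_N^i\|_2^2=O(a_N)$. Then, for every $\delta'>0$,*
$$\Pr\Big(\max_i\Big|M(\psi_N^i)-\int\psi_N^iw_N\Big|\le\delta'a_N\Big)\ge\exp\Big\{-\int\frac{w_N^2}{4\gamma p_N(1-p_N)}-o(a_N)\Big\}.$$

*Proof.* We tilt the flip rates, and use (ii) to show that $U$ stays close to $p_N$. See Appendix A.4. ∎

## 5 Applications

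### 5.1 Consensus in a large region

Let $K\subset\mathbb R^d$ be compact and convex, with non-empty interior. Define
$$C_\rho(K)=\inf\{I(m):m=1\text{ a.e. on }K\},$$
and let $\operatorname{cap}(K)=\inf\{\|\nabla f\|_2^2:f\in\dot H^1,\ f=1\text{ a.e. on }K\}$.

**Theorem 2.** *We have $(1-\rho)^2\operatorname{cap}(K)/(d\gamma)\le C_\rho(K)<\infty$, and*
$$\lim_{N\to\infty}N^{2-d}\log\nu_\rho\big(\eta\equiv1\text{ on }NK\cap\mathbb Z^d\big)=-C_\rho(K).$$
*The infimum defining $C_\rho(K)$ has a unique minimiser $m_K$. Conditionally on consensus, $m^N\to m_K$ in probability.*

*Proof.* See Appendix A.6. ∎

### 5.2 Occupation times

Let $O_t=t^{-1}\int_{-t}^0\eta_s(0)\,ds$. Fix a smooth probability density $\chi$ supported in the unit ball, let $\chi_\epsilon=\epsilon^{-d}\chi(\cdot/\epsilon)$, and put
$$F_\epsilon(p)=\int_{-1}^0\int\chi_\epsilon(x)\,p(s,x)\,dx\,ds .$$

**Theorem 3.**

(a) *Let $d=3$. The limit $F(p)=\lim_{\epsilon\to0}F_\epsilon(p)$ exists whenever $J(p,m)<\infty$. The family $O_t$ satisfies the large deviation principle with speed $\sqrt t$ and rate function*
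$$I_3(\alpha)=\inf\{J(p,m):F(p)=\alpha\}.$$
*This function is convex, finite on $(0,1)$, and vanishes only at $\rho$.*

(b) *Let $d=4$. The family $O_t$ satisfies the large deviation principle on $[0,1]$ with speed $t/\log t$ and rate function*
$$I_4(\alpha)=\frac{\pi^2}{4\gamma}\big(\arcsin\sqrt\alpha-\arcsin\sqrt\rho\big)^2 .$$

*Proof.* See Appendices A.7 and A.8. ∎

Table 1 summarises the results.

**Table 1.** Speeds and rates for the stationary voter model.

| Observable | Dimension | Speed | Rate |
|---|---|---|---|
| Density profile | $d\ge3$ | $N^{d-2}$ | $I(m)$ |
| Consensus in $NK$ | $d\ge3$ | $N^{d-2}$ | $C_\rho(K)$ |
| Occupation time | $d=3$ | $\sqrt t$ | $I_3(\alpha)$ |
| Occupation time | $d=4$ | $t/\log t$ | $I_4(\alpha)$ |

## 6 Discussion

We have identified the large deviations of the stationary voter model at their natural speed. The microscopic dynamics enter only through the diffusion constant and the escape probability $\gamma$. Transience allows the replacement to be made over a bounded time, and concavity of $p(1-p)$ removes the need for a two-block estimate.

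Some questions remain open. We have no closed form for $C_\rho(K)$ or $I_3$, and we have treated only the process in equilibrium. For occupation times in $d\ge5$ the speed is $t$, the relevant tilts are not small, and Propositions 2 and 3 do not apply.

## Appendix A Collected proofs

### A.1 Proof of Proposition 1

For smooth, compactly supported $g$ on $\mathbb R^d$ and $h$ on $H$, define
$$\ell(p,m)=\int g\,(m-\rho)+\int_Hh\,(p-\rho),\qquad q(s)=e^{-s\mathcal A}g+\int_s^0e^{(t-s)\mathcal A}h(t)\,dt .$$
Then $q\in L^2\cap L^\infty$, since $d\ge3$. Condition (2) is equivalent to $\ell(p,m)=\int_Hqw$ for all $g,h$. We claim that
$$J(p,m)=\sup_{g,h}\Big\{\ell(p,m)-\gamma\int_Hq^2p(1-p)\Big\}. \tag{8}$$

Denote the supremum by $\tilde J$. Completing the square gives $\tilde J\le J$. Conversely, suppose that $\tilde J<\infty$. Scaling $(g,h)$ gives $\ell^2\le4\gamma\tilde J\int q^2p(1-p)$. By the Riesz representation theorem, there is $f$ with $\ell=\int qf\,p(1-p)$ for all $g,h$, and $\int f^2p(1-p)\le4\gamma\tilde J$. Then $w=fp(1-p)$ satisfies (2), and $J\le\tilde J$.

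(a) For any $\bar p$ we have $p(1-p)\le\bar p^2+(1-2\bar p)p$, with equality at $\bar p=p$. So (8) exhibits $J$ as a supremum of continuous affine functions. It is therefore convex and lower semicontinuous. By compactness, $I$ has the same properties and its infimum is attained.

Suppose that midpoint convexity holds with equality for two points of finite cost. Then it holds with equality almost everywhere for the integrand in (3). Since $p(1-p)$ is strictly concave, at almost every point either $p_1=p_2$ or $w_1+w_2=0$. In the first case equality forces $w_1=w_2$, and in the second it forces $w_1=w_2=0$. By (2), the two points coincide. Strict convexity passes to $I$ because the infimum is attained.

(b) Translate $p$, or replace it by $p(t/\lambda^2,x/\lambda)$.

(c) We have $J\ge\|w\|_2^2/\gamma$, so the lower bound follows from (1). For the upper bound take $p(t)=e^{-t\mathcal A}m$ and $w=-2\mathcal Ap$. Then (2) holds, $p\in[\delta,1-\delta]$, and $\|w\|_2^2=\|\nabla m\|_2^2/d$. ∎

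### A.2 Proof of Lemma 1

Let $T_\tau$ be the voter semigroup. We first show that
$$\varepsilon(\tau):=\sup_{\eta,x}\big|T_\tau c_x(\eta)-2\gamma P_\tau\eta(x)\{1-P_\tau\eta(x)\}\big|\to0. \tag{9}$$
Let $X,Y$ be independent walks started from $x$ and a uniformly chosen neighbour, and let $\sigma$ be their meeting time. Then $\Pr(\sigma=\infty)=\gamma$, and by duality
$$T_\tau c_x(\eta)=\Pr\{\eta(X_\tau)\ne\eta(Y_\tau),\ \sigma>\tau\}.$$
For $r\le\tau$, replacing $\{\sigma>\tau\}$ by $\{\sigma>r\}$ changes this by at most $\Pr(r<\sigma<\infty)$.

Given the walks up to time $r$, the variables $\eta(X_\tau)$ and $\eta(Y_\tau)$ are independent, with means $P_{\tau-r}\eta(X_r)$ and $P_{\tau-r}\eta(Y_r)$. For fixed $r$ and $z$, we have $\|k_{\tau-r}(z,\cdot)-k_\tau(x,\cdot)\|_1\to0$. Both means therefore differ from $P_\tau\eta(x)$ by $o(1)$, uniformly in $\eta$. Letting $\tau\to\infty$ and then $r\to\infty$ proves (9).

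By duality again, flipping site $z$ changes each of $T_rc_x(\eta)$ and $P_r\eta(x)$ by at most
$$\bar k_r(x,z)=k_r(x,z)+\frac1{2d}\sum_{y\sim x}k_r(y,z).$$
This kernel has row and column sums equal to $2$. By Dynkin's formula, both $c_x(\eta_t)-T_\tau c_x(\eta_{t-\tau})$ and $\eta_t(x)-U(t,x)$ are stochastic integrals over $s\in(t-\tau,t]$, with integrands bounded by $\bar k_{t-s}(x,z)$. Integrating against $v$ gives stochastic integrals with envelope
$$b(s,z)=\int_s^{(s+\tau)\wedge0}\sum_x|v(t,x)|\,\bar k_{t-s}(x,z)\,dt .$$
Young's inequality gives the norm bounds, and (9) bounds the remainder. ∎

### A.3 Proof of Proposition 2

We drop the index $N$ from $\varphi$ and $p$. Since $\|\varphi\|_\infty\to0$,
$$\log Z(\hat\varphi)=M(\varphi)-\tfrac12\int\varphi^2c+o(a_N), \tag{10}$$
with a deterministic bound on the error.

Fix $\tau$, and apply Lemma 1 with $v=\varphi^2/2$ and with $v=\gamma\varphi^2(1-2p)$. The resulting stochastic integrals are negligible, because $\|\varphi^2\|_2\le\|\varphi\|_\infty\|\varphi\|_2$. Also
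$$U(1-U)-p^2-(1-2p)U=-(U-p)^2\le0 .$$
Hence
$$X_N\le\log Z(\hat\varphi)+\varepsilon(\tau)\|\varphi\|_2^2+S_N+o(a_N),$$
with $S_N$ negligible. Apply Markov's inequality to $Z(\hat\varphi)$ and (5) to $S_N$, and then let $\tau\to\infty$. ∎

### A.4 Proof of Proposition 3

We drop the index $N$ from $w$, $p$ and $f$. Put $\varphi=w/\{2\gamma p(1-p)\}$ and $dQ=Z(\hat\varphi)\,d\Pr$. Under $Q$ the flip rates are $ce^{\hat\varphi}$. We may assume that $\|\varphi\|_\infty\le1$. Any $S(F)$ with envelope $b$ is then the sum of a $Q$-martingale, of $L^2$ norm at most $2\|b\|_2$, and the drift $\int Fc\,(e^{\hat\varphi}-1)$. In particular,
$$\mathrm E_Q|S(F)|\le2\|b\|_2+2\|\varphi\|_\infty\|b\|_1, \tag{11}$$
$$\mathrm E_Q\Big|M(\psi)-\int\psi\varphi c\Big|\le2\|\psi\|_2+\|\varphi\|_\infty\int|\psi\varphi|. \tag{12}$$

Fix $\tau$ and let $\mathsf e(t,x)=\mathrm E_Q|U(t,x)-p(t,x)|$. Apply Lemma 1 with $v=\psi\varphi$, and bound $S_2$ by (11). Since $|2\gamma\varphi U(1-U)-w|\le C|w||U-p|$, we obtain for large $N$
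$$\mathrm E_Q\Big|M(\psi)-\int\psi w\Big|\le3\|\psi\|_2+C\int|\psi w|\,\{\mathsf e+\varepsilon(\tau)+o(1)\}. \tag{13}$$
Here $C$ does not depend on $\tau$, $N$ or $\psi$, and the $o(1)$ term is uniform in $\psi$.

Now take $\psi=\psi_{t,x}$ from (6). Then $M(\psi)=U(t,x)-\rho$ and $\int\psi w=p(t,x)-\rho+O(\tau\|w\|_\infty)$. Moreover
$$\|\psi\|_2^2=\int_\tau^\infty k_{2s}(0,0)\,ds,$$
which tends to zero as $\tau\to\infty$ by transience. Set $\tilde{\mathsf e}=\mathsf e+2\varepsilon(\tau)+1/\tau$. For large $N$, (13) gives
$$\tilde{\mathsf e}\le\varepsilon_1(\tau)+C\,V(|w|\tilde{\mathsf e}),$$
where $\varepsilon_1(\tau)\to0$. Use condition (ii) with $2C$ in place of $C$. This yields $\sup(\tilde{\mathsf e}/f)\le\varepsilon_1+\frac12\sup(\tilde{\mathsf e}/f)$, and hence $\mathsf e\le2B\varepsilon_1(\tau)$ everywhere.

Insert this bound in (13), and let $N\to\infty$ and then $\tau\to\infty$. For every sequence with $\|\psi\|_2^2=O(a_N)$, we get
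$$M(\psi)=\int\psi w+o(a_N)\qquad\text{in }L^1(Q).$$
This applies to each $\psi_N^i$, and to $\varphi$. By (12), also $\int\varphi^2c=\int\varphi w+o(a_N)$ in $L^1(Q)$. So (10) gives
$$\log Z(\hat\varphi)=\tfrac12\int\varphi w+o(a_N)=\int\frac{w^2}{4\gamma p(1-p)}+o(a_N)$$
in $Q$-probability. The event $E$ in the proposition has $Q(E)\to1$, and $\Pr(E)=\mathrm E_Q\{Z(\hat\varphi)^{-1};E\}$. The result follows. ∎

### A.5 Proof of Theorem 1

Let $a_N=N^{d-2}$, and take $g,h,\ell,q$ as in Appendix A.1. With the cells $B_x=(x+[0,1)^d)/N$, define
$$g_N(x)=N^{d-2}\int_{B_x}g,\qquad h_N(t,x)=N^{d-4}\int_{B_x}h(t/N^2,\cdot),$$
and $\varphi_N(s,\cdot)=P_{-s}g_N+V^*h_N(s,\cdot)$. By (6) and (7),
$$M(\varphi_N)=a_N\,\ell(p^N,m^N). \tag{14}$$

The functions $q_N(s,x)=N^2\varphi_N(N^2s,\lfloor Nx\rfloor)$ are uniformly bounded. By the central limit theorem, they converge to $q$ uniformly on bounded time intervals. Their spatial $L^1$ norms are bounded, and $\|q_N(s)\|_2^2\le C|s|^{-d/2}$ for large $|s|$. Hence $q_N\to q$ in $L^2(H)$. In particular, $\|\varphi_N\|_\infty\to0$ and $\|\varphi_N\|_2^2=O(a_N)$.

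*Upper bound.* Fix $(p,m)\in\mathcal X$ and $y<J(p,m)$. By (8), we can choose $g,h$ so that the continuous function
$$\Psi(p',m')=\ell(p',m')-\gamma\int_Hq^2\{p^2+(1-2p)p'\}$$
exceeds $y$ at $(p,m)$. For some $y'>y$, it then exceeds $y'$ on a neighbourhood of $(p,m)$.

Let $p_N(t,x)$ be the average of $p(t/N^2,\cdot)$ over $B_x$. After rescaling, these averages converge to $p$ locally in $L^1$. By (14), the variable in Proposition 2 is
$$X_N=a_N\{\Psi(p^N,m^N)+o(1)\},$$
with a deterministic bound on the error. The neighbourhood therefore has probability at most $e^{-ya_N+o(a_N)}$. Compactness of $\mathcal X$ gives the upper bound for all closed sets.

*Lower bound for regular profiles.* Suppose that (2) holds with $w$ continuous and compactly supported, and that $p\in[\delta,1-\delta]$. Put $w_N(t,x)=N^{-2}w(t/N^2,x/N)$. After rescaling, $\rho+Vw_N$ converges uniformly to $p$, so condition (i) of Proposition 3 holds.

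If $w$ vanishes before time $-T$, take $f_N=\exp\{\beta(t/N^2+T)_+\}$. Then $V(|w_N|f_N)\le\|w\|_\infty f_N/\beta$, which gives condition (ii) for large $\beta$.

The exponent in Proposition 3 is $-a_N\{J(p,m)+o(1)\}$, and $\int\varphi_Nw_N=a_N\{\ell(p,m)+o(1)\}$. Finitely many functionals $\ell$ define a base of neighbourhoods in $\mathcal X$. By (14), every neighbourhood of $(p,m)$ therefore has probability at least $e^{-a_N\{J(p,m)+o(1)\}}$.

*Approximation.* It remains to approximate any point of finite cost by regular points, without increasing the cost in the limit. We do so in three steps. Each step moves $w$ arbitrarily little in $L^2$, and hence moves $(p,m)$ arbitrarily little in $\mathcal X$.

1. Replace $w$ by $(1-\epsilon)w$. The new $p$ is $(1-\epsilon)p+\epsilon\rho$, which is bounded away from $0$ and $1$. By convexity, $J$ does not increase.
2. Convolve $w$ and $p$ with a smooth probability density supported at small positive time lags and small spatial lags. This preserves (2) and the bounds on $p$. By Jensen's inequality, $J$ does not increase. The new $w$ is continuous and vanishes at infinity.
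3. Multiply $w$ by a continuous cut-off equal to one on a large compact set. Splitting the time integral at lag one gives $\|\mathcal Gv\|_\infty\le\|v\|_\infty+C\|v\|_2$, since $d\ge3$. So $p$ changes uniformly little, and $J$ converges by dominated convergence.

Lower semicontinuity and compactness show that $J$ is a good rate function. ∎

### A.6 Proof of Theorem 2

Let $A=NK\cap\mathbb Z^d$ and $\xi_t=\xi_t^A$. For finite $B$, write $\nu[B]=\nu_\rho(\eta\equiv1\text{ on }B)$. Let $K_\delta$ be the dilation of $K$ by the factor $1+\delta$ about an interior point. By Proposition 1(b), $C_\rho(K_\delta)=(1+\delta)^{d-2}C_\rho(K)$.

*Upper bound.* For large $N$, consensus on $A$ implies $m^N=1$ on $K_{-\delta}$, which is a closed condition. Theorem 1 and $\delta\downarrow0$ give $\limsup N^{2-d}\log\nu[A]\le-C_\rho(K)$.

*A bound on the dual.* We claim that
$$n(s):=\mathrm E\sum_{x\in\xi_s}e^{\operatorname{dist}(x,A)/\sqrt s}\le CN^d/s,\qquad1\le s\le N^2. \tag{15}$$
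For a single walk $X$ from the origin, $C_0=\sup_{s\ge1}\mathrm Ee^{|X_s|/\sqrt s}$ is finite. So (15) holds for $s\in[1,2]$.

For $2s\le N^2$, split the sum defining $n(2s)$ at distance $\Lambda\sqrt{2s}$ from $A$. By density decay, the near part is at most $C_\Lambda N^d/s$. The far part is at most
$$e^{-(\sqrt2-1)\Lambda}\,\mathrm E\sum_{x\in\xi_{2s}}e^{\operatorname{dist}(x,A)/\sqrt s}\le C_0e^{-(\sqrt2-1)\Lambda}n(s).$$
Choose $\Lambda$ so that the last factor in front of $n(s)$ is at most $1/4$. Then $2s\,n(2s)\le2C_\Lambda N^d+s\,n(s)/2$, and (15) follows by iteration.

By duality and stationarity, $\nu[A]=\mathrm E\,\nu[\xi_s]$. Positive correlations and Jensen's inequality give $\nu[A]\ge\rho^{\mathrm E|\xi_{N^2}|}\ge e^{-CN^{d-2}}$. Together with the upper bound, this shows that $C_\rho(K)<\infty$. The capacity bound follows from Proposition 1(c).

*Lower bound.* Fix $\delta>0$, and choose $r>0$ so that $K_\delta$ contains the $r$-neighbourhood of $K$. The set
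$$\mathcal O=\Big\{m:\int_{K_\delta}(1-m)<\epsilon\Big\}$$
is open, so $\liminf N^{2-d}\log\nu_\rho(m^N\in\mathcal O)\ge-C_\rho(K_\delta)$.

Let $T=\theta N^2$ with $\theta\in(0,1)$. Call a site *near* if it is within distance $rN/2$ of $A$, and *far* otherwise. If $\eta$ has profile in $\mathcal O$, $x$ is near and $N$ is large, then
$$1-P_T\eta(x)\le\beta:=Ce^{-r/(3\sqrt\theta)}+C\epsilon\theta^{-d/2}.$$
The first term bounds the probability that the walk moves further than $rN/3$. The second uses $k_T\le CT^{-d/2}$. We take $\theta$ and $\epsilon$ so small that $\beta\le1/2$.

Run the stationary process for time $T$ and use positive correlations. For any finite set $B$ with near part $B'$ and far part $B''$, this gives
$$\nu[B]\ge\nu[B']\,\rho^{|B''|}\ge\nu_\rho(m^N\in\mathcal O)\,(1-\beta)^{|B'|}\rho^{|B''|}.$$
Take $B=\xi_T$, and use Jensen's inequality and (15). We obtain
$$\liminf N^{2-d}\log\nu[A]\ge-C_\rho(K_\delta)-\frac C\theta\Big\{\beta+e^{-r/(2\sqrt\theta)}\log(1/\rho)\Big\}.$$
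Let $\epsilon$, $\theta$ and $\delta$ tend to zero, in this order.

*The conditional law.* The minimiser $m_K$ exists and is unique by Proposition 1(a). Let $\mathcal F$ be a closed set with $m_K\notin\mathcal F$. As $\delta\downarrow0$, the compact sets $\mathcal F\cap\{m=1\text{ on }K_{-\delta}\}$ decrease to $\mathcal F\cap\{m=1\text{ on }K\}$. By lower semicontinuity, the infimum of $I$ over them exceeds $C_\rho(K)$ for small $\delta$. So the conditional probability of $\{m^N\in\mathcal F\}$ tends to zero. ∎

### A.7 Proof of Theorem 3(a)

Let $d=3$ and $N=\sqrt t$. By (7),
$$N\{O_t-F_\epsilon(p^N)\}=M(\varphi),\qquad\varphi=N^{-1}V^*(1_{[-t,0]}\mu).$$
Here $\mu$ is $\delta_0$ minus the probability measure that gives mass $\int_{B_x}\chi_\epsilon$ to each site $x$. For large $N$, its Fourier transform satisfies $|\hat\mu(\zeta)|\le2\min(1,\epsilon N|\zeta|)$.

The symbol of the walk generator is comparable to $-|\zeta|^2$ on $[-\pi,\pi]^3$. Plancherel's theorem in space and Young's inequality in time give
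$$\|\varphi\|_2^2\le C\int_{[-\pi,\pi]^3}\frac{|\hat\mu(\zeta)|^2}{|\zeta|^4}\,d\zeta\le C\epsilon N .$$
Also $\|\varphi\|_\infty\le2G(0)/N$. Applying (4) to $\pm\lambda\varphi$ and optimising over $\lambda$ gives
$$\limsup_{N\to\infty}N^{-1}\log\Pr\{|O_t-F_\epsilon(p^N)|>\delta\}\le-\delta^2/(C\epsilon). \tag{16}$$

The same Fourier estimate in the continuum gives
$$|F_\epsilon(p)-F_{\epsilon'}(p)|^2\le C\max(\epsilon,\epsilon')\,\|w\|_2^2\le C\max(\epsilon,\epsilon')\,J(p,m).$$
Thus the continuous functions $F_\epsilon$ converge to $F$ uniformly on the sublevel sets of $J$. By (16), the variables $F_\epsilon(p^N)$ are exponentially good approximations of $O_t$. Under these two conditions the contraction principle applies to $F$ (Dembo and Zeitouni, 1998, Theorem 4.2.23), which proves the large deviation principle.

The function $I_3$ is convex because $F$ is affine. It is a good rate function, and $J$ vanishes only at $p\equiv\rho$, so $I_3$ vanishes only at $\rho$. For $\alpha\in(0,1)$, let $z:H\to[0,1]$ be smooth and compactly supported, with $z=1$ near $[-1,0]\times\{0\}$. Then $p=\rho+(\alpha-\rho)z$ has finite cost and $F(p)=\alpha$. ∎

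### A.8 Proof of Theorem 3(b)

Let $d=4$, and set
$$R=\sqrt t,\qquad L=\log R,\qquad a_t=t/L,\qquad\kappa_0=8/\pi^2,\qquad\kappa=\gamma\kappa_0 .$$
Write $\langle x\rangle=1+|x|$, $s(x)=\min(1,\log\langle x\rangle/L)$ and $b(x)=G(x)1\{\langle x\rangle\le R\}/L$. Let $\mathbb 1$ denote the indicator of the time interval $[-t,0]$.

*Kernel estimates.* Let $\omega$ be continuous on $[0,1]$, and put $\mu_\omega(y)=L\,b(y)^2\omega\{s(y)\}$. The asymptotics of $G$ give, uniformly in $x$,
$$\sum_{\langle y\rangle\le\langle x\rangle}\mu_\omega(y)=\kappa_0\int_0^{s(x)}\omega+o(1), \tag{17}$$
$$\sum_yG(x-y)\,b(y)\,\omega\{s(y)\}=\kappa_0\int_{s(x)}^1\omega+o(1). \tag{18}$$
For (18), the terms with $|y|\le\Lambda\langle x\rangle$ contribute $O_\Lambda(1/L)$. In the remaining terms, $G(x-y)/G(y)$ is uniformly close to one when $\Lambda$ is large.

We also need the following. For $\mu=\delta_0$ or $\mu=\mu_\omega$,
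$$L^{-1}V^*(\mathbb 1\mu)=\mathbb 1\,b(x)\sum_{\langle y\rangle\le\langle x\rangle}\mu(y)+\mathsf r,\qquad\|\mathsf r\|_2^2=o(a_t),\quad\|\mathsf r\|_\infty\to0. \tag{19}$$

The supremum bound is immediate, since $G$ and $\sum|\mu|$ are bounded. For the $L^2$ bound, let $G_r=\int_0^rk_u(0,\cdot)\,du$. At time $-r$, the function $V^*(\mathbb 1\delta_0)$ equals $G_r$ if $r\le t$, and $G_r-G_{r-t}$ if $r>t$.

For $1\le r\le t$ we have $0\le G-G_r\le C/r$ and $\sum_xG_r(x)=r$. It follows that $\|G_r-G1_{|x|\le\sqrt r}\|_{\ell^2}^2=O(1)$. Also $\sum_{\sqrt r<|x|\le R}G^2\le C\{1+\log(t/r)\}$. For $r>t$ we have $\|G_r-G_{r-t}\|_{\ell^2}\le C\log\{r/(r-t)\}$. Integrating over $r$ gives
$$\|V^*(\mathbb 1\delta_0)-\mathbb 1\,G\,1_{|x|\le R}\|_2^2=O(t),$$
which proves (19) for $\delta_0$.

Now translate this estimate to a source $y$ with $|y|\le R$. Replacing the cut-off $|x-y|\le R$ by $|x|\le3R$ costs a further $O(t)$. Summing against $\mu=\mu_\omega$, we obtain
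$$\|V^*(\mathbb 1\mu)-\mathbb 1\,(G*\mu)\,1_{|x|\le3R}\|_2^2=O(t).$$
Since $|\mu(y)|\le C/(L\langle y\rangle^4)$, the sources with $|y|>|x|/\Lambda$ contribute $O_\Lambda\{G(x)/L\}$ to $G*\mu(x)$. For the other sources, $G(x-y)/G(x)$ is close to one when $\Lambda$ and $|x|$ are large. Hence
$$\frac{G*\mu(x)}{G(x)}-\sum_{\langle y\rangle\le\langle x\rangle}\mu(y)$$
is bounded, and tends to zero as $|x|$ and $L$ tend to infinity. The sum of $G^2$ over $|x|\le3R$ is $O(L)$, and its part with $\langle x\rangle>R$ is $O(1)$. This proves (19).

*The optimal profile.* Fix $\alpha\in(0,1)$ with $\alpha\ne\rho$, and put $\vartheta=\arcsin\sqrt\alpha-\arcsin\sqrt\rho$. For $s\in[0,1]$, define
$$\theta(s)=\arcsin\sqrt\alpha-\vartheta s,\qquad\bar p=\sin^2\theta,\qquad\psi=\frac{2\vartheta}{\kappa\sin2\theta}.$$
Then $\bar p(0)=\alpha$ and $\bar p(1)=\rho$. Direct differentiation gives
$$\bar p'=-2\kappa\psi\,\bar p(1-\bar p),\qquad\psi'=\kappa\psi^2(1-2\bar p),\qquad\kappa\psi^2\bar p(1-\bar p)=\vartheta^2/\kappa. \tag{20}$$

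*Upper bound.* Apply Proposition 2 with $\varphi=\mathbb 1\,b\,\psi\{s(x)\}$ and $p=\bar p\{s(x)\}$. By (17), (19) and the second identity in (20),
$$\varphi-\gamma V^*\{\varphi^2(1-2p)\}=\psi(0)L^{-1}V^*(\mathbb 1\delta_0)+\mathsf r,$$
where $M(\mathsf r)$ is negligible. Using (7) and (17), the variable in Proposition 2 is
$$X_t=a_t\Big[\psi(0)(O_t-\rho)-\kappa\int_0^1\psi^2\{\bar p^2+(1-2\bar p)\rho\}+o(1)\Big]+M(\mathsf r).$$
We have $\bar p^2+(1-2\bar p)\rho=\bar p(1-\bar p)-(1-2\bar p)(\bar p-\rho)$. Integration by parts and (20) then give
$$\kappa\int_0^1\psi^2\{\bar p^2+(1-2\bar p)\rho\}=\psi(0)(\alpha-\rho)-\vartheta^2/\kappa .$$
Consequently,
$$X_t=a_t\{\psi(0)(O_t-\alpha)+\vartheta^2/\kappa+o(1)\}+M(\mathsf r).$$
Since $\psi(0)$ has the sign of $\vartheta$, Proposition 2 and (5) give
$$\limsup a_t^{-1}\log\Pr\{\vartheta(O_t-\alpha)\ge0\}\le-\vartheta^2/\kappa. \tag{21}$$

*Lower bound.* Take $w=-\mathbb 1\,b\,\bar p'\{s(x)\}/\kappa_0$, which has constant sign. By (18), $Vw$ lies between $0$ and $\bar p\{s(x)\}-\rho+o(1)$. So condition (i) of Proposition 3 holds.

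We have $G-G_r\le C/r$ and $\sum_xb(x)=O(t/L)$. For each $\delta>0$, it follows that
$$\rho+Vw=\bar p\{s(x)\}+o(1),$$
uniformly in $x$ and in times in $[-(1-\delta)t,0]$. By (17) and (20), the cost in Proposition 3 is therefore
$$a_t\Big\{\int_0^1\frac{\bar p'^2}{4\kappa\bar p(1-\bar p)}+o(1)\Big\}=a_t\{\vartheta^2/\kappa+o(1)\}.$$

For condition (ii), let $f(x)=\max\{1,(R/\langle x\rangle)^{\beta/L}\}$, so that $1\le f\le e^\beta$. For $L\ge\beta$,
$$V(|w|f)\le\frac CL\,R^{\beta/L}\sum_y\langle x-y\rangle^{-2}\langle y\rangle^{-2-\beta/L}\le C\Big(\frac1L+\frac1\beta\Big)f(x).$$
Thus (ii) holds when $\beta$ is large.

Finally, take the test function $\psi^1=L^{-1}V^*(\mathbb 1\delta_0)$. It satisfies $\|\psi^1\|_2^2=O(a_t)$ by (19), and
$$M(\psi^1)=a_t(O_t-\rho),\qquad\int\psi^1w=a_t\{\alpha-\rho+o(1)\}.$$
Proposition 3 now gives, for every $\delta>0$,
$$\liminf a_t^{-1}\log\Pr(|O_t-\alpha|\le\delta)\ge-\vartheta^2/\kappa. \tag{22}$$

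We have $a_t\vartheta^2/\kappa=I_4(\alpha)\,t/\log t$. The function $I_4$ is continuous on $[0,1]$ and monotone on each side of $\rho$. Hence (21) and (22) yield the large deviation principle. ∎
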